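\documentclass[11pt]{amsart}
\usepackage[colorlinks,citecolor=blue,urlcolor=black,linkcolor=black]{hyperref}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Alph{mainthm}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\newcommand\zfc{\textsf{\textup{ZFC}}}
\newcommand\gch{\textsf{\textup{GCH}}}
\newcommand\ch{\textsf{\textup{CH}}}
\newcommand\di{\textsf{\textup{DI}}}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\col}{Col}
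\setlist[enumerate,1]{label={(\roman*)}}

\title[The limit of the Erd\H{o}s--Rado theorem]{Walks on ordinals, dense ideals\\and the limit of the Erd\H{o}s--Rado theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine how far the Erd\H{o}s--Rado relation $\omega_2\rightarrow(\omega_1+1)^2_\omega$ can consistently be improved.
Relative to a huge cardinal, $\gch$ is consistent with $\omega_2\rightarrow(\omega_1^2+1)^2_\omega$,
whereas $\omega_2\nrightarrow(\omega_1^2+2)^2_\omega$ is a theorem of $\zfc$.
With only two colours, $\zfc$ still refutes the order type $\omega_1^2+\omega^2$.

The positive result uses dense ideals on two consecutive cardinals, and the negative ones use walks on ordinals.
All three hold with any infinite regular cardinal in the role of $\omega$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Beyond Erd\H{o}s and Rado}
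The relation $\nu\rightarrow(\alpha)^2_\theta$ asserts that every colouring $c:[\nu]^2\rightarrow\theta$ has a homogeneous set of order type $\alpha$.
By the Erd\H{o}s--Rado theorem \cite{ER56}, $\ch$ implies
$$\omega_2\rightarrow(\omega_1+1)^2_\omega.$$
Sierpi\'nski's colouring shows that $\ch$ is necessary here, and that homogeneous sets of size $\aleph_2$ need not exist.
What remains is a question about order types: \emph{how long a homogeneous set can one hope for?}

One cardinal lower, and for finitely many colours, there is no bound at all:
Baumgartner and Hajnal \cite{BH73} proved that $\omega_1\rightarrow(\alpha)^2_k$ for all $\alpha<\omega_1$ and $k<\omega$.
Above $\omega_1$, already the step from $\kappa+1$ to $\kappa+2$ is difficult, as is stressed in \cite{BHT93}.
Here are the main results that take this step:
\begin{enumerate}
\item $\ch$ implies $\omega_2\rightarrow(\omega_1+n)^2_k$ for all $n,k<\omega$ (Baumgartner, Hajnal and Todor\v{c}evi\'c \cite{BHT93});
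\item it is consistent that $\omega_2\rightarrow(\omega_1\cdot2+1,\alpha)^2$ for all $\alpha<\omega_2$ (Laver \cite{Lav82});\footnote{The relation $\nu\rightarrow(\beta,\alpha)^2$ asks, of a colouring with two colours, for a homogeneous set of type $\beta$ in the first colour or of type $\alpha$ in the second.}
\item $\ch$ and an $\aleph_1$-dense ideal on $\omega_1$ imply $\omega_2\rightarrow(\omega_1^2+1,\alpha)^2$ for all $\alpha<\omega_2$ (Foreman and Hajnal \cite{FH03});
\item $(2^{<\kappa})^+\rightarrow(\kappa+\zeta)^2_\theta$ holds if $\kappa$ is regular and there is a strongly compact cardinal below $\kappa$ and above $\zeta$ and $\theta$ (Shelah \cite{She03}).
\end{enumerate}

The first three results concern finitely many colours, and the fourth says nothing about small cardinals.
For countably many colours, the relation $\omega_2\rightarrow(\omega_1+2)^2_\omega$ fails if there is a Kurepa tree (see Proposition~\ref{kurepa}),
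and we know of no earlier model in which it holds.

\subsection{The exact bound}
In this paper the problem is solved for countably many colours.
Our first result shows that the Erd\H{o}s--Rado theorem can be improved a long way without giving up any colours.

\begin{mainthm}\label{thma}
If a huge cardinal is consistent, then so is $\gch$ together with the following assertion.
For every infinite regular cardinal $\lambda$, letting $\kappa:=\lambda^+$,
$$\kappa^+\rightarrow(\kappa^2+1)^2_\lambda.$$
\end{mainthm}

Our second result shows that not one more point can be added, in any model.

\begin{mainthm}\label{thmb}
For every infinite cardinal $\lambda$, letting $\kappa:=\lambda^+$,
$$\kappa^+\nrightarrow(\kappa^2+2)^2_\lambda.$$
\end{mainthm}

Thus, modulo a huge cardinal, \emph{the largest order type $\alpha$ for which $\omega_2\rightarrow(\alpha)^2_\omega$ is consistent is $\omega_1^2+1$}.
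In particular, $\omega_2\rightarrow(\omega_1+2)^2_\omega$ is independent of $\gch$.

With two colours we do not have the exact bound, but we locate it up to a countable summand.

\begin{mainthm}\label{thmc}
For every infinite cardinal $\lambda$, letting $\kappa:=\lambda^+$,
$$\kappa^+\nrightarrow(\kappa^2+\lambda\cdot\omega)^2_2.$$
In particular, $\omega_2\nrightarrow(\omega_1^2+\omega^2)^2_2$.
\end{mainthm}

So the ordinal $\omega_1^2$ in the Foreman--Hajnal theorem is not an artefact of its proof.
It also follows that the Baumgartner--Hajnal theorem has no consistent analogue at $\omega_2$, a possibility raised by Erd\H{o}s and Hajnal \cite{EH74}.

Let us describe the proofs, taking $\lambda=\omega$.
A set of type $\omega_1^2$ consists of uncountably many blocks of type $\omega_1$.
For Theorem~\ref{thma}, we grow all the blocks side by side, and a dense ideal on $\omega_1$ controls the colour with which later points see a given block.
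This scheme is due to Foreman and Hajnal.
The obstacle to using it with many colours is that the colour inside a block need not match the colour between blocks.
We remove it with a second ideal, on $\omega_2$.
After a stabilization in the style of \cite[Lemma~1.1]{She03}, every colour that occurs at all occurs inside every positive set.
We then spread each block generically over the positive sets of the second ideal.
As a result, the colour inside a block may be chosen last.
The two ideals come from a theorem of Eskew and Hayut \cite{EsH24}, and this is our only use of large cardinals.

For Theorems \ref{thmb} and \ref{thmc}, we attach to every $z<\omega_2$ a function $f_z:z\rightarrow\omega_1$, in such a way that any two of them agree only on a countable set.
Given countably many points above a set of type $\omega_1^2$, their functions take distinct values at the supremum $\delta$ of some block.
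Todor\v{c}evi\'c's walks \cite{Tod87} from these points to a late member of that block all pass through $\delta$.
A colouring that reads $f_z$ along the walk can therefore tell the points apart.

\subsection{Organization of this paper}
Section~\ref{walks} collects what we need about walks and constructs the functions $f_z$.
Section~\ref{colourings} contains the two colourings.

Sections \ref{ideals} and \ref{homog} do not depend on the preceding two.
In Section~\ref{ideals}, we state our hypothesis on ideals, stabilize the colours and construct a single block.
In Section~\ref{homog}, the blocks are assembled into a homogeneous set.

Theorems \ref{thma}, \ref{thmb} and \ref{thmc} are deduced in Section~\ref{final}.

\subsection{Notation and conventions}
The letter $\lambda$ always stands for an infinite cardinal, and $\kappa$ for $\lambda^+$.
Order types such as $\kappa^2$ and $\lambda\cdot\omega$ are computed in ordinal arithmetic.
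We write $c(y,z)$ for $c(\{y,z\})$ when $y<z$.
For sets of ordinals, $Y<Z$ means that $y<z$ for all $y\in Y$ and $z\in Z$.

A \emph{normal ideal} on a regular cardinal $\nu$ is a proper ideal that contains the bounded sets and is closed under diagonal unions. Such an ideal is $\nu$-complete.
For an ideal $I$, the collection of $I$-positive sets is denoted by $I^+$, and $X\s_IY$ means that $X\setminus Y\in I$.
A statement holds for \emph{$I$-almost all} $x\in X$ iff the set of $x\in X$ for which it fails is in $I$.
The Boolean completion of a poset $\mathbb P$ is denoted by $\mathcal B(\mathbb P)$,
and $\col(\mu,\nu)$ is the poset of partial functions from $\mu$ to $\nu$ of size less than $\mu$.

\section{Walks on ordinals}\label{walks}

Fix a sequence $\langle C_\beta\mid\beta<\kappa^+\rangle$ such that $C_{\beta+1}=\{\beta\}$ for every $\beta$,
and $C_\beta$ is a club in $\beta$ of order type $\cf(\beta)$ for every nonzero limit $\beta$.

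\begin{defn}[Todor\v{c}evi\'c, \cite{Tod87}]
For $y\le z<\kappa^+$, the \emph{walk from $z$ to $y$} is the finite sequence $z=\beta_0>\beta_1>\dots>\beta_m=y$ given by $\beta_{i+1}:=\min(C_{\beta_i}\setminus y)$. Put:
\begin{itemize}
\item $W(y,z):=\{\beta_1,\dots,\beta_m\}$;
\item $\rho_1(y,z):=\sup\{\otp(C_{\beta_i}\cap y)\mid i<m\}$.
\end{itemize}
\end{defn}

Note that $W(y,z)\s[y,z)$ and $\rho_1(y,z)<\kappa$.
The next lemma is standard (see \cite{Tod07}), and we include its short proof.

\begin{lemma}\label{through}
Suppose that $\delta<\kappa^+$ has cofinality $\kappa$, that $Z\s[\delta,\kappa^+)$ has size at most $\lambda$, and that $\nu<\kappa$.
Then, for all sufficiently large $y<\delta$ and all $z\in Z$:
\begin{enumerate}
\item the walk from $z$ to $y$ is the walk from $z$ to $\delta$ followed by the walk from $\delta$ to $y$;
\item $\rho_1(y,z)=\rho_1(y,\delta)>\nu$.
\end{enumerate}
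\end{lemma}
\begin{proof}
At most $\lambda$ ordinals $\beta>\delta$ are visited by the walks from members of $Z$ to $\delta$.
For each of them, $\otp(C_\beta\cap\delta)<\kappa$, so that $C_\beta\cap\delta$ is bounded in $\delta$.
Hence, for all large $y<\delta$, we have $C_\beta\cap y=C_\beta\cap\delta$ for all these $\beta$ at once.
This gives Clause~(i), and also $\rho_1(y,z)=\max\{\rho_1(\delta,z),\rho_1(y,\delta)\}$.
Clause~(ii) follows, since $\rho_1(y,\delta)\ge\otp(C_\delta\cap y)$, and the latter tends to $\kappa$ as $y$ tends to $\delta$.
\end{proof}

\begin{defn}
For a set of ordinals $Y$ of order type $\kappa^2$, let $\Delta(Y)$ consist of the suprema of the initial segments of $Y$ of order type $\kappa\cdot(j+1)$, for $j<\kappa$.
\end{defn}

The set $\Delta(Y)$ has size $\kappa$. Every $\delta\in\Delta(Y)$ has cofinality $\kappa$, equals $\sup(Y\cap\delta)$, and lies below some member of $Y$.

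Whenever $2^\lambda=\kappa$, we fix an enumeration $\langle u_\xi\mid\xi<\kappa\rangle$ of all functions from $\lambda$ to $[\kappa]^{<\omega}$,
and call the least $\xi$ with $u=u_\xi$ the \emph{index} of $u$.

\begin{lemma}\label{functions}
There is a sequence of functions $\langle f_z:z\rightarrow\kappa\mid z<\kappa^+\rangle$ such that:
\begin{enumerate}
\item for all $z<z'<\kappa^+$, we have $f_z(\beta)<f_{z'}(\beta)$ for all but at most $\lambda$ many $\beta<z$;
\item if $2^\lambda=\kappa$, then for every $z'<\kappa^+$ and every increasing sequence $\langle z_\iota\mid\iota<\lambda\rangle$ of ordinals below $z'$,
the index of $\iota\mapsto\{f_{z_\iota}(\beta)\}$ is smaller than $f_{z'}(\beta)$ for all but at most $\lambda$ many $\beta<z_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We define $f_{z'}$ by recursion on $z'$.
Each requirement asks $f_{z'}$ to exceed an already defined partial function from $z'$ to $\kappa$, with at most $\lambda$ exceptions.
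There are at most $\kappa$ requirements, since $2^\lambda=\kappa$ implies $\kappa^\lambda=\kappa$.
List the partial functions as $\langle h_\eta\mid\eta<\kappa\rangle$, allowing empty ones. Fix an injection $e:z'\rightarrow\kappa$, and let
$$f_{z'}(\beta):=\sup\{h_\eta(\beta)+1\mid \eta\le e(\beta)\ \&\ \beta\in\dom(h_\eta)\}.$$
The $\eta^{\text{th}}$ requirement can fail at $\beta$ only if $e(\beta)<\eta$, and there are at most $\lambda$ such $\beta$.
\end{proof}

\section{Two colourings}\label{colourings}

Throughout this section, $\langle f_z\mid z<\kappa^+\rangle$ is as in Lemma~\ref{functions}.
As a warm-up, here is the easy obstruction mentioned in the introduction.
Its polarized form goes back to Galvin (see \cite{Gar26}), and for $\lambda=\omega$ its hypothesis follows from the existence of a Kurepa tree.

\begin{prop}[folklore]\label{kurepa}
If there are $\kappa^+$ many pairwise eventually different functions from $\kappa$ to $\lambda$, then $\kappa^+\nrightarrow(\kappa+2)^2_\lambda$.
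\end{prop}
\begin{proof}
List the functions as $\langle h_z\mid z<\kappa^+\rangle$, and give $(y,z)$ the colour $h_z(\rho_1(y,z))$.
Suppose that $Y<\{z,z'\}$, where $\otp(Y)=\kappa$ and $z\neq z'$.
By Lemma~\ref{through} with $\delta:=\sup(Y)$, there is $y\in Y$ such that $\rho_1(y,z)=\rho_1(y,z')$ lies beyond all points of agreement of $h_z$ and $h_{z'}$.
Then $(y,z)$ and $(y,z')$ have different colours.
\end{proof}

With $\kappa^2$ in place of $\kappa$, no hypothesis is needed.

\begin{thm}\label{manycolours}
There is a colouring $d:[\kappa^+]^2\rightarrow\lambda$ such that, for all $z<z'<\kappa^+$ and every $Y\s z$ of order type $\kappa^2$,
there is $y\in Y$ with $d(y,z)\neq d(y,z')$.
\end{thm}
\begin{proof}
For each $\mu<\kappa$, fix an injection $e_\mu:{}^{<\omega}(\mu+1)\rightarrow\lambda$.
Given $y<z$, let $\beta_0>\dots>\beta_m$ be the walk from $z$ to $y$, let $\mu:=\rho_1(y,z)$, and put
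$$r(y,z):=\langle\min\{f_z(\beta_{m-i}),\mu\}\mid i<m\rangle,\qquad d(y,z):=e_\mu(r(y,z)).$$

Let $z,z',Y$ be as in the statement.
As $|\Delta(Y)|=\kappa$, there is $\delta\in\Delta(Y)$ with $f_z(\delta)<f_{z'}(\delta)$.
Use Lemma~\ref{through} to find $y\in Y\cap\delta$ such that both walks to $y$ pass through $\delta$, and
$$\mu:=\rho_1(y,\delta)=\rho_1(y,z)=\rho_1(y,z')>f_{z'}(\delta).$$
Let $i$ be the number of steps in the walk from $\delta$ to $y$.
Then $r(y,z)(i)=f_z(\delta)$ and $r(y,z')(i)=f_{z'}(\delta)$, so $r(y,z)\neq r(y,z')$.
Both sequences are coded by the same injection $e_\mu$, and hence $d(y,z)\neq d(y,z')$.
\end{proof}

To cut the number of colours down to two, we shall use a diagonalization of the kind familiar from \cite{EHR65}.
At level $\mu$ it can handle only $\lambda$ many sets, so we have to make sure that the set we care about is among them.
The values read at the steps of the walk below $\delta$ might spoil this.
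The point is that each step can spoil at most one of $\omega$ consecutive segments, and that a walk has finitely many steps.

\begin{thm}\label{twocolours}
Suppose that $2^\lambda=\kappa$. There is a colouring $c:[\kappa^+]^2\rightarrow\kappa$ such that $c[Y\times Z]=\kappa$
for all subsets $Y<Z$ of $\kappa^+$ with $\otp(Y)=\kappa^2$ and $\otp(Z)=\lambda\cdot\omega$.
\end{thm}
\begin{proof}
For $\mu<\kappa$, let $\mathcal V_\mu$ be the family of those sets of size $\lambda$ that have the form
$$\Big\{\bigcup\nolimits_{\xi\in a}u_\xi(\iota)\ \Big|\ \iota<\lambda\Big\}$$
for some finite $a\s\mu$.
There are at most $\lambda$ pairs $(V,\tau)\in\mathcal V_\mu\times(\mu+1)$, so we may choose for each of them an element of $V$, without repetitions.
This yields a map $o_\mu:[\kappa]^{<\omega}\rightarrow\mu+1$ that sends every $V\in\mathcal V_\mu$ onto $\mu+1$.
Given $y<z$, let $\mu:=\rho_1(y,z)$, and put
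$$R(y,z):=f_z[W(y,z)]\cap\mu,\qquad c(y,z):=o_\mu(R(y,z)).$$

Let $Y,Z$ be as in the statement, and let $\tau<\kappa$.
For $m<\omega$ and $\iota<\lambda$, write $z_{m,\iota}$ for the $(\lambda\cdot m+\iota)^{\text{th}}$ element of $Z$, and let $Z_m:=\{z_{m,\iota}\mid\iota<\lambda\}$.
By Lemma~\ref{functions}, there is a set $E$ of size at most $\lambda$ such that, for every $\beta\in\min(Z)\setminus E$:
\begin{enumerate}[(a)]
\item $z\mapsto f_z(\beta)$ is strictly increasing over $Z$;
\item for every $m<\omega$, the index of $\iota\mapsto\{f_{z_{m,\iota}}(\beta)\}$ is smaller than $f_{z_{m+1,0}}(\beta)$.
\end{enumerate}
Pick $\delta\in\Delta(Y)\setminus E$.
For $m<\omega$, let $\xi_m$ be the index of $\iota\mapsto f_{z_{m,\iota}}[W(\delta,z_{m,\iota})]$.
Fix $\nu<\kappa$ above $\tau$, above every $\xi_m$, and above every element of $\bigcup_{z\in Z}f_z[W(\delta,z)]$.

Now pick $y\in Y\cap\delta$ above $E\cap\delta$ that satisfies the conclusion of Lemma~\ref{through} for $Z$ and $\nu$, and let $\mu:=\rho_1(y,\delta)$.
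For every $z\in Z$, we have $\rho_1(y,z)=\mu>\nu$ and $W(y,z)=W(\delta,z)\cup W(y,\delta)$.
Moreover, $W(y,\delta)$ is disjoint from $E$.

\begin{claim}
There is $m<\omega$ such that $\{R(y,z)\mid z\in Z_m\}\in\mathcal V_\mu$.
\end{claim}
\begin{proof}
By (a), for each $\beta\in W(y,\delta)$ there is at most one $m$ with
$$f_{z_{m,0}}(\beta)<\mu\le f_{z_{m+1,0}}(\beta).$$
As $W(y,\delta)$ is finite, we may fix an $m$ for which this happens at no $\beta\in W(y,\delta)$.
Each $\beta\in W(y,\delta)$ then falls under one of two cases:
\begin{itemize}
\item[$\br$] $f_{z_{m,0}}(\beta)\ge\mu$. By (a), $f_z(\beta)\ge\mu$ for all $z\in Z_m$.
\item[$\br$] $f_{z_{m+1,0}}(\beta)<\mu$. By (a), $f_z(\beta)<\mu$ for all $z\in Z_m$. By (b), the index of $\iota\mapsto\{f_{z_{m,\iota}}(\beta)\}$ is smaller than $\mu$.
\end{itemize}
Let $a$ consist of $\xi_m$ and the indices that arise in the second case.
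Then $a$ is a finite subset of $\mu$, and $R(y,z_{m,\iota})=\bigcup_{\xi\in a}u_\xi(\iota)$ for every $\iota<\lambda$.

Finally, $f_z(\delta)\in R(y,z)$ for every $z\in Z_m$, and these $\lambda$ ordinals are pairwise distinct because $\delta\notin E$.
Since each $R(y,z)$ is finite, the set $\{R(y,z)\mid z\in Z_m\}$ has size $\lambda$.
\end{proof}

As $\tau<\mu$, the choice of $o_\mu$ gives $z\in Z_m$ with $c(y,z)=\tau$.
\end{proof}

\section{Dense ideals}\label{ideals}

\begin{defn}
For a regular $\lambda$, the principle $\di_\lambda$ asserts that $2^\lambda=\kappa$ and that there are normal ideals $I$ on $\kappa$ and $J$ on $\kappa^+$ such that
$$\mathcal P(\kappa)/I\cong\mathcal B(\col(\lambda,\kappa))\quad\text{and}\quad\mathcal P(\kappa^+)/J\cong\mathcal B(\col(\kappa,\kappa^+)).$$
\end{defn}

\begin{fact}[Eskew--Hayut, {\cite[Main Theorem]{EsH24}}]\label{eh}
Relative to a huge cardinal, it is consistent that $\gch$ holds and that every infinite regular cardinal $\mu$ admits a normal ideal $I$ on $\mu^+$ with $\mathcal P(\mu^+)/I\cong\mathcal B(\col(\mu,\mu^+))$.
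\end{fact}

\begin{fact}[McAloon for $\lambda=\omega$; see {\cite[\S14]{Cum10}} or {\cite[\S2]{EsH24}}]\label{absorb}
Suppose that $\lambda$ is regular, and that $\mathbb P$ is a separative poset of size $\kappa$ in which decreasing sequences of length less than $\lambda$ have lower bounds.
If $\mathbb P$ collapses $\kappa$ to $\lambda$, then $\mathcal B(\mathbb P)\cong\mathcal B(\col(\lambda,\kappa))$.
\end{fact}

In this section and the next, $\lambda$ is regular, $I$ and $J$ witness $\di_\lambda$, and $c:[\kappa^+]^2\rightarrow\lambda$ is a fixed colouring.
For $y<\kappa^+$ and $\tau<\lambda$, write
$$\Gamma_\tau(y):=\{z<\kappa^+\mid y<z\ \&\ c(y,z)=\tau\}.$$

As $\col(\lambda,\kappa)$ has size $\kappa$, we may fix $\mathcal E\s I^+$ of size $\kappa$ such that every $X\in I^+$ satisfies $X'\s_IX$ for some $X'\in\mathcal E$.
As the tree $T:={}^{<\kappa}\kappa^+$ is dense in $\col(\kappa,\kappa^+)$, we may fix $J$-positive sets $\langle D_s\mid s\in T\rangle$ such that:
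\begin{itemize}
\item[(D1)] if $s\s t$, then $D_t\s_JD_s$;
\item[(D2)] if $S\cap D_s\in J^+$, then $D_t\s_JS$ for some $t\supseteq s$. Moreover, every $S\in J^+$ satisfies $D_t\s_JS$ for some $t\in T$.
\end{itemize}
Note that the union of a chain of at most $\lambda$ members of $T$ is in $T$.

\subsection{Stabilizing the colours}
The following is a variation on \cite[Lemma~1.1]{She03}; compare also \cite[Lemma~3.8]{BHT93}.

\begin{lemma}\label{stable}
There are $A\in J^+$ and $\Sigma\s\lambda$ such that:
\begin{enumerate}
\item $c(y,z)\in\Sigma$ for all $y<z$ in $A$;
\item for every $\tau\in\Sigma$ and every $J$-positive $S\s A$, we have $S\cap\Gamma_\tau(y)\in J^+$ for $J$-almost all $y\in S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Say that $\tau$ \emph{vanishes} on $S$ iff $S\cap\Gamma_\tau(y)\in J$ for every $y\in S$.
We build an increasing sequence $\langle s_\tau\mid\tau\le\lambda\rangle$ in $T$, starting with $s_0:=\emptyset$ and taking unions at limits. Given $s_\tau$:
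\begin{itemize}
\item[$\br$] If $\tau$ vanishes on some $J$-positive subset of $D_{s_\tau}$, let $S_\tau$ be such a subset, and pick $s_{\tau+1}\supseteq s_\tau$ with $D_{s_{\tau+1}}\s_JS_\tau$.
\item[$\br$] Otherwise, put $\tau$ in $\Sigma$, and let $S_\tau:=D_{s_\tau}$ and $s_{\tau+1}:=s_\tau$.
\end{itemize}
The set $A_0:=\bigcap_{\tau<\lambda}S_\tau$ is $J$-positive, since $D_{s_\lambda}\s_JA_0$.
For each $y\in A_0$, the set $\bigcup_{\tau\in\lambda\setminus\Sigma}(A_0\cap\Gamma_\tau(y))$ is in $J$ and lies above $y$.
By normality, the union of all these sets is in $J$. Removing it from $A_0$ leaves a $J$-positive set $A$ that satisfies (i).

For (ii), note that $\tau$ vanishes on $\{y\in S\mid S\cap\Gamma_\tau(y)\in J\}$.
This is a subset of $D_{s_\tau}$, so it is in $J$ because $\tau\in\Sigma$.
\end{proof}

Fix $A$ and $\Sigma$ as in the lemma.

\subsection{Blocks}
Let $\theta:=(2^{\kappa^+})^+$.
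By a \emph{model} we mean an $N\prec H_\theta$ of size $\kappa$ such that $\kappa\s N$, ${}^\lambda N\s N$, and $c$, $I$, $J$, $\mathcal E$, $A$ and $\langle D_s\mid s\in T\rangle$ are in $N$.
Since $\kappa^\lambda=\kappa$, every element of $H_\theta$ belongs to some model.
For a model $N$, the set $\delta_N:=N\cap\kappa^+$ is an ordinal below $\kappa^+$.

\begin{defn}\label{block}
Let $B\s A$ be $J$-positive. A \emph{block in $B$} is a pair $(N,g)$, where $N$ is a model and $g:\kappa\rightarrow B\cap N$, such that:
\begin{enumerate}
\item $g^{-1}[Z]\in I$ for every $Z\in J\cap N$;
\item for every $X\in I^+$, there is $s\in T\cap N$ such that $D_s\s_JB$, and $X\cap g^{-1}[D_t]\in I^+$ for every $t\in T\cap N$ extending $s$.
\end{enumerate}
\end{defn}

Clause~(ii) says that, however the block is thinned out on the side of $I$, it remains dense below some condition on the side of $J$.

\begin{lemma}\label{blocksexist}
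There is a block in every $J$-positive $B\s A$.
\end{lemma}
\begin{proof}
Fix a model $N$ with $B\in N$, and $r\in T\cap N$ with $D_r\s_JB$.
Let $R:=\{t\in T\cap N\mid r\s t\}$, ordered by reverse inclusion.
This is a separative poset of size $\kappa$ in which decreasing sequences of length less than $\kappa$ have lower bounds.
So Fact~\ref{absorb} applies to $R\times\col(\lambda,\kappa)$, and there is a dense embedding
$$\pi:R\times\col(\lambda,\kappa)\rightarrow\mathcal P(\kappa)/I.$$
For $t\in R$, let $E_t\s\kappa$ represent $\pi(t,\emptyset)$. Then:
\begin{enumerate}[(a)]
\item if $t,t'\in R$ are incomparable, then $E_t\cap E_{t'}\in I$;
\item for every $X\in I^+$, there is $s\in R$ such that $X\cap E_t\in I^+$ for all $t\in R$ extending $s$.
\end{enumerate}
To see (b), pick $(s,q)$ such that $\pi(s,q)$ is below the class of $X$. If $t\supseteq s$, then $\pi(t,q)$ is below the class of $X\cap E_t$.

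Enumerate $R$ as $\langle t_\xi\mid\xi<\kappa\rangle$ and $J\cap N$ as $\langle Z_\xi\mid\xi<\kappa\rangle$.
By (a) and the normality of $I$, there is $G\s\kappa$ with $\kappa\setminus G\in I$ such that, for every $\alpha\in G$, the set
$$F_\alpha:=\{t_\xi\mid\xi<\alpha\ \&\ \alpha\in E_{t_\xi}\}$$
is a chain. For $\alpha\in\kappa\setminus G$, let $F_\alpha:=\emptyset$.
For every $\alpha<\kappa$, consider
$$S_\alpha:=\{y\in B\mid\forall t\in F_\alpha\,(y\in D_t)\ \&\ \forall\xi<\alpha\,(y\notin Z_\xi)\}.$$
We have $D_u\s_JS_\alpha$ for $u:=r\cup\bigcup F_\alpha$, so $S_\alpha$ is nonempty.
Also, $S_\alpha\in N$, since ${}^\lambda N\s N$.
Hence we may pick $g(\alpha)\in S_\alpha\cap N$.

For every $\xi<\kappa$, we have $g^{-1}[Z_\xi]\s\xi+1$, which gives Clause~(i) of Definition~\ref{block}.
We also have $(E_{t_\xi}\cap G)\setminus(\xi+1)\s g^{-1}[D_{t_\xi}]$.
So $E_t\s_Ig^{-1}[D_t]$ for every $t\in R$, and Clause~(ii) follows from (b).
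\end{proof}

\section{Assembling a homogeneous set}\label{homog}

We first line up $\kappa$ many blocks below a single point $z^*$.

\begin{lemma}\label{scaffold}
There are $z^*\in A$ and a sequence $\langle(B_j,N_j,g_j,X_j,\tau_j)\mid j<\kappa\rangle$ such that, for every $j<\kappa$,
the set $B_j\s A$ is $J$-positive and contains $z^*$, $(N_j,g_j)$ is a block in $B_j$, $X_j\in I^+$ and $\tau_j\in\Sigma$.
Furthermore, for all $i<j<\kappa$ and $z\in B_j$:
\begin{enumerate}[(1)]
\item $z\ge\delta_{N_i}$;
\item $c(g_i(\alpha),z)=\tau_i$ for $I$-almost all $\alpha\in X_i$;
\item $c(g_i(\alpha),z)=c(g_i(\alpha),z^*)$ for all $\alpha<j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Using Lemma~\ref{blocksexist}, fix a map $\Phi$ that assigns a block in $B$ to every $J$-positive $B\s A$.
Then $\Phi\in H_\theta$, so there is a model $M$ with $\Phi\in M$. Note that $\mathcal E\s M$.
As $J$ is $\kappa^+$-complete, we may pick $z^*\in A\setminus\bigcup(J\cap M)$.
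Thus, every subset of $\kappa^+$ that belongs to $M$ and contains $z^*$ is $J$-positive.

We proceed by recursion on $j$. We maintain that each tuple is in $M$, and that for each $i$, Clauses (1) and (2) hold for $z=z^*$.
At stage $j$, let $B_j$ be the set of all $z\in A$ that satisfy (1)--(3) for every $i<j$.
This set is defined from $A$, $c$, $I$, the sequence of earlier tuples, and the function $(i,\alpha)\mapsto c(g_i(\alpha),z^*)$ from $j\times j$ to $\lambda$.
All of these are in $M$, because ${}^\lambda M\s M$.
So $B_j\in M$, and as $z^*\in B_j$, it is $J$-positive.

Let $(N_j,g_j):=\Phi(B_j)$, which is in $M$.
The ordinal $\delta_{N_j}$ belongs to $J\cap M$, so $z^*\ge\delta_{N_j}$.
As $I$ is $\kappa$-complete, there is $\tau_j<\lambda$ for which $\{\alpha<\kappa\mid c(g_j(\alpha),z^*)=\tau_j\}$ is $I$-positive.
Choose $X_j\in\mathcal E$ that is contained in this set modulo $I$.
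Finally, $\tau_j\in\Sigma$ by Lemma~\ref{stable}(i).
\end{proof}

\begin{thm}\label{positive}
If $\lambda$ is regular and $\di_\lambda$ holds, then $\kappa^+\rightarrow(\kappa^2+1)^2_\lambda$.
\end{thm}
\begin{proof}
We show that our fixed colouring $c$ has a homogeneous set of order type $\kappa^2+1$.
Take the objects given by Lemma~\ref{scaffold}.
Fix $\tau\in\Sigma$ such that $K:=\{j<\kappa\mid\tau_j=\tau\}$ is cofinal in $\kappa$, and write $\Gamma(y)$ for $\Gamma_\tau(y)$.
By Lemma~\ref{scaffold}(1), whenever $i<j<\kappa$,
\begin{equation}\label{order}
\im(g_i)<\im(g_j)<\{z^*\}\quad\text{and}\quad\im(g_i)\s N_j.
\end{equation}
For each $j\in K$, let $s_j\in T\cap N_j$ be given by Definition~\ref{block}(ii) for $(N_j,g_j)$ and $X_j$.
In particular, $D_{s_j}\s_JB_j$.

\begin{claim}\label{upward}
Suppose that $j<k$ are in $K$, and that $S\s_JB_k$ is $J$-positive.
Then $S\cap\Gamma(g_j(\alpha))\in J^+$ for $I$-almost all $\alpha\in X_j$.
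\end{claim}
\begin{proof}
Let $X:=\{\alpha\in X_j\mid S\cap\Gamma(g_j(\alpha))\in J\}$.
As $J$ is $\kappa^+$-complete, there is $z\in S\cap B_k$ that lies in $\Gamma(g_j(\alpha))$ for no $\alpha\in X$.
So $c(g_j(\alpha),z)\neq\tau$ for all $\alpha\in X$, and Lemma~\ref{scaffold}(2) implies that $X\in I$.
\end{proof}

An \emph{approximation} is a sequence $\langle(Y_j,t_j)\mid j\in a\rangle$, where $a\s K$ has size at most $\lambda$, such that:
\begin{enumerate}[(a)]
\item for every $j\in a$, $Y_j$ is a subset of $\im(g_j)$ of size at most $\lambda$;
\item all pairs from $\{z^*\}\cup\bigcup_{j\in a}Y_j$ have colour $\tau$;
\item for every $j\in a$, $s_j\s t_j\in T\cap N_j$;
\item for all $i\le j$ in $a$ and every $x\in Y_i$, $D_{t_j}\s_J\Gamma(x)$.
\end{enumerate}
An approximation is \emph{extended} by enlarging $a$, the sets $Y_j$ and the sequences $t_j$.
The coordinatewise union of an increasing sequence of fewer than $\kappa$ approximations is again an approximation,
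by (D1) and since each $N_j$ is closed under $\lambda$-sequences.

\begin{claim}\label{newblock}
Every approximation $\langle(Y_j,t_j)\mid j\in a\rangle$ has an extension with a new index above all members of $a$.
\end{claim}
\begin{proof}
Pick $k\in K$ above all members of $a$, so large that $Y_i\s g_i[k]$ for every $i\in a$.
If $i\in a$ and $x\in Y_i$, then $c(x,z^*)=\tau$, so $B_k\s\Gamma(x)$ by Clauses (1) and (3) of Lemma~\ref{scaffold}.
As $D_{s_k}\s_JB_k$, we may put $Y_k:=\emptyset$ and $t_k:=s_k$.
\end{proof}

\begin{claim}\label{newpoint}
For every approximation $\langle(Y_j,t_j)\mid j\in a\rangle$ and every $j\in a$, there is an extension in which $Y_j$ gains a single new point, above all its old ones.
\end{claim}
\begin{proof}
Write $D:=D_{t_j}$. By (c) and the choice of $s_j$, the set $X:=X_j\cap g_j^{-1}[D]$ is $I$-positive.
Each of the following requirements on $y:=g_j(\alpha)$ is met by $I$-almost all $\alpha\in X$.
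\begin{itemize}
\item[$\br$] \emph{$y\in\Gamma(x)$, for a given $x\in Y_i$ with $i\in a$, $i\le j$.}
By (d) and \eqref{order}, $D\setminus\Gamma(x)$ is in $J\cap N_j$. Now apply Definition~\ref{block}(i).
\item[$\br$] \emph{$c(y,z)=\tau$, for $z=z^*$ or for a given $z\in Y_k$ with $k\in a$, $k>j$.}
In both cases, $z\in B_l$ for some $l>j$. Now apply Lemma~\ref{scaffold}(2).
\item[$\br$] \emph{$D\cap\Gamma(y)\in J^+$.}
As $D\s_JB_j\s A$ and $\tau\in\Sigma$, Lemma~\ref{stable}(ii) shows that $\{x\in D\cap A\mid D\cap\Gamma(x)\in J\}$ is in $J$.
This set belongs to $N_j$, and $y\in D\cap A$, so Definition~\ref{block}(i) applies again.
\item[$\br$] \emph{$D_{t_k}\cap\Gamma(y)\in J^+$, for a given $k\in a$ with $k>j$.}
As $D_{t_k}\s_JB_k$, this is Claim~\ref{upward}.
\end{itemize}
There are at most $\lambda$ requirements and $I$ is $\kappa$-complete, so some $y\in\im(g_j)$ meets them all.
Add $y$ to $Y_j$. By the first two requirements, $y$ is above the old points of $Y_j$, and (b) is preserved.

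For every $k\in a$ with $k\ge j$, we have $y\in N_k$ and $D_{t_k}\cap\Gamma(y)\in J^+$.
By (D2) and elementarity, $t_k$ has an extension $t'_k\in T\cap N_k$ with $D_{t'_k}\s_J\Gamma(y)$.
Replacing each such $t_k$ by $t'_k$ restores (d).
\end{proof}

Now build an increasing sequence of approximations of length $\kappa$, starting with the empty one and taking unions at limits.
At each successor stage, apply Claim~\ref{newblock} once, and then apply Claim~\ref{newpoint} once to each of the at most $\lambda$ current indices, taking unions along the way.
In the end we have $\kappa$ many indices $j$, and for each of them a set $Y_j\s\im(g_j)$ of order type $\kappa$.
By (b) and \eqref{order}, the union of these sets together with $z^*$ is homogeneous and has order type $\kappa^2+1$.
\end{proof}

\section{Putting it together}\label{final}

\begin{proof}[Proof of Theorem~\ref{thma}]
In the model of Fact~\ref{eh}, $\di_\lambda$ holds for every infinite regular $\lambda$. Apply Theorem~\ref{positive}.
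\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmb}]
A set of order type $\kappa^2+2$ has the form $Y\cup\{z,z'\}$ with $Y\s z<z'$ and $\otp(Y)=\kappa^2$.
No such set is homogeneous for the colouring of Theorem~\ref{manycolours}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmc}]
There are two cases.

$\br$ If $2^\lambda\ge\kappa^+$, then Sierpi\'nski's relation $2^\lambda\nrightarrow(\lambda^+)^2_2$ (see \cite{ER56}) already gives $\kappa^+\nrightarrow(\kappa)^2_2$.

$\br$ If $2^\lambda=\kappa$, let $c$ be given by Theorem~\ref{twocolours}.
The colouring $(y,z)\mapsto\min\{c(y,z),1\}$ takes both values on every set of order type $\kappa^2+\lambda\cdot\omega$.
\end{proof}

\begin{cor}
Suppose that $\lambda$ is regular and $\di_\lambda$ holds. For every ordinal $\alpha$,
$$\kappa^+\rightarrow(\alpha)^2_\lambda\iff\alpha\le\kappa^2+1.\qed$$
\end{cor}

For finitely many colours, our results leave a countable interval undecided.

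\begin{question}
For which ordinals $\zeta$ with $2\le\zeta<\omega^2$ is $\omega_2\rightarrow(\omega_1^2+\zeta)^2_2$ consistent?
\end{question}

We have not tried to reduce the large cardinal hypothesis. By Proposition~\ref{kurepa}, some such hypothesis is needed,
since the nonexistence of Kurepa trees makes $\omega_2$ inaccessible in $\mathsf L$.

\begin{question}
What are the consistency strengths of $\omega_2\rightarrow(\omega_1+2)^2_\omega$ and of $\omega_2\rightarrow(\omega_1^2+1)^2_\omega$?
\end{question}

\begin{thebibliography}{BHT93}

\bibitem[BH73]{BH73}
James Baumgartner and Andr\'as Hajnal.
\newblock A proof (involving Martin's axiom) of a partition relation.
\newblock {\em Fund. Math.}, 78:193--203, 1973.

\bibitem[BHT93]{BHT93}
James Baumgartner, Andr\'as Hajnal, and Stevo Todor\v{c}evi\'c.
\newblock Extensions of the Erd\H{o}s--Rado theorem.
\newblock In {\em Finite and infinite combinatorics in sets and logic (Banff, 1991)}, pages 1--17. Kluwer, 1993. arXiv:math/9311207.

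\bibitem[Cum10]{Cum10}
James Cummings.
\newblock Iterated forcing and elementary embeddings.
\newblock In {\em Handbook of set theory}, pages 775--883. Springer, 2010.

\bibitem[EH74]{EH74}
Paul Erd\H{o}s and Andr\'as Hajnal.
\newblock Unsolved and solved problems in set theory.
\newblock In {\em Proceedings of the Tarski Symposium}, Proc. Sympos. Pure Math. XXV, pages 269--287. Amer. Math. Soc., 1974.

\bibitem[EHR65]{EHR65}
Paul Erd\H{o}s, Andr\'as Hajnal, and Richard Rado.
\newblock Partition relations for cardinal numbers.
\newblock {\em Acta Math. Acad. Sci. Hungar.}, 16:93--196, 1965.

\bibitem[ER56]{ER56}
Paul Erd\H{o}s and Richard Rado.
\newblock A partition calculus in set theory.
\newblock {\em Bull. Amer. Math. Soc.}, 62:427--489, 1956.

\bibitem[EsH24]{EsH24}
Monroe Eskew and Yair Hayut.
\newblock Dense ideals.
\newblock arXiv:2410.14359, 2024.

\bibitem[FH03]{FH03}
Matthew Foreman and Andr\'as Hajnal.
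\newblock A partition relation for successors of large cardinals.
\newblock {\em Math. Ann.}, 325:583--623, 2003.

\bibitem[Gar26]{Gar26}
Shimon Garti.
\newblock Quadruples and cubes.
\newblock arXiv:2609.11239, 2026.

\bibitem[Lav82]{Lav82}
Richard Laver.
\newblock An $(\aleph_2,\aleph_2,\aleph_0)$-saturated ideal on $\omega_1$.
\newblock In {\em Logic Colloquium '80}, pages 173--180. North-Holland, 1982.

\bibitem[She03]{She03}
Saharon Shelah.
\newblock A partition relation using strongly compact cardinals.
\newblock {\em Proc. Amer. Math. Soc.}, 131:2585--2592, 2003. Numbering as in arXiv:math/0103155.

\bibitem[Tod87]{Tod87}
Stevo Todor\v{c}evi\'c.
\newblock Partitioning pairs of countable ordinals.
\newblock {\em Acta Math.}, 159:261--294, 1987.

\bibitem[Tod07]{Tod07}
Stevo Todor\v{c}evi\'c.
\newblock {\em Walks on ordinals and their characteristics}, volume 263 of {\em Progress in Mathematics}.
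\newblock Birkh\"auser, 2007.

\end{thebibliography}
\end{document}
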